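\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\delta}
\newcommand{\lam}{\lambda}
\newcommand{\nn}[1]{\langle #1\rangle}

\begin{document}
\title[An exact law on lines]{An exact law for multiplicative Diophantine approximation on lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

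\begin{abstract}
We determine, up to a null set, the multiplicatively $\psi$-approximable points on any planar line that is not parallel to an axis. The function $\psi$ is only assumed to be non-increasing, the inhomogeneous shift is arbitrary, and there is no Diophantine hypothesis. The criterion is the divergence of an explicit series. In particular, the two-logarithm theorem of Chow and Yang holds for every shift on every such line that is not rational. The series depends on the point, and necessarily so: the zero--one law fails on lines, and every measurable set occurs as a set of approximable points.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Multiplicative Diophantine approximation}

Let $\nn x$ be the distance from $x\in\R$ to the nearest integer. Littlewood conjectured that $\liminf n\nn{n\alpha}\nn{n\beta}=0$ for all real $\alpha,\beta$. The metric theory asks how small the product becomes at a typical point. Fix a non-increasing function $\psi:\N\to(0,1]$ and a shift $\gamma=(\gamma_1,\gamma_2)\in\R^2$. We call $(\alpha,\beta)$ \emph{approximable} if
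\begin{equation}\label{main}
\nn{n\alpha-\gamma_1}\nn{n\beta-\gamma_2}<\psi(n)
\end{equation}
for infinitely many $n\in\N$. For $\gamma=0$, Gallagher \cite{Gal} proved that almost all or almost no points of the plane are approximable, according as
\begin{equation}\label{galseries}
\sum_n\psi(n)\log n
\end{equation}
diverges or converges. For non-degenerate planar curves, the convergence half of this dichotomy is due to Badziahin and Levesley \cite{BL}, and the divergence half was recently obtained by Datta and Jana \cite{DJ}.

On a line, the answer depends on the arithmetic of the coefficients. Lines parallel to an axis were studied by Beresnevich, Haynes and Velani \cite{BHV}, by Chow \cite{Chow}, and, for arbitrary shifts, by Chow and Technau \cite{CT}. Our subject is all the other lines,
\[
L_{a,b}=\{(\alpha,\beta)\in\R^2:\alpha=a\beta+b\}\qquad(a\ne0).
\]
The strongest divergence statement for these that we know of is the following result from \cite{CY}.

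\begin{thm}[Chow--Yang]\label{CYthm}
On every line in the plane, almost every point satisfies $\liminf n(\log n)^2\nn{n\alpha}\nn{n\beta}=0$.
\end{thm}

This concerns the functions $\psi(n)=c/(n\log^2n)$ and the shift $\gamma=0$. For the convergence side, put $\eps_q=\max\{\nn{qa},\nn{qb}\}$, and let $\omega(a,b)$ be the supremum of those $w$ for which $\eps_q<q^{-w}$ infinitely often. Building on \cite{Kle} and \cite{CY}, Huang \cite{Hua} showed that almost no point of $L_{a,b}$ is approximable if $\gamma=0$, $\omega(a,b)<2$ and \eqref{galseries} converges; see \cite{CSTY} for higher dimensions. Chow and Yu \cite{CYu} allow shifts on Diophantine hyperplanes, but their divergence theorem needs ambient dimension at least nine.

We solve the problem for all $a\neq0$, $b$, $\gamma$ and $\psi$. Call an integer $n>32$ \emph{resonant} if there are coprime integers $q,r,s$ with
\begin{equation}\label{resdef}
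1\le q\le n^{3/5},\qquad \eps:=\max\{|qa-r|,|qb-s|\}\le n^{-4/5}.
\end{equation}
The triple is then unique, by \eqref{prop} below, and the rational line $q\alpha=r\beta+s$ is close to $L_{a,b}$. Put $w_n(\alpha,\beta)=\log n$ if $n$ is not resonant, and otherwise put
\[
w_n(\alpha,\beta)=\log(q+n\eps)+\frac1{\nn{q(n\alpha-\gamma_1)-r(n\beta-\gamma_2)}+q\sqrt{\psi(n)}}.
\]

\begin{thm}\label{exact}
Let $a\ne0$ and $b$ be real, let $\gamma\in\R^2$, and let $\psi:\N\to(0,1]$ be non-increasing. Then the set of approximable points of $L_{a,b}$ agrees, up to a null subset of $L_{a,b}$, with the set of points at which
\[
\sum_{n>32}\psi(n)\,w_n(\alpha,\beta)=\infty.
\]
\end{thm}

Monotonicity cannot be dropped. On the line $\alpha=\beta$ with $\gamma=0$, the statement is Khintchine's theorem for $\sqrt\psi$, to which the counterexample of Duffin and Schaeffer \cite{DS} applies.

Our first application is the inhomogeneous form of Theorem \ref{CYthm}, with a complete list of exceptions. For lines parallel to an axis, see \cite{CT}.

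\begin{thm}\label{twologs}
Let $a\ne0$ and $\gamma\in\R^2$. If $(a,b)\notin\Q^2$, then almost every point of $L_{a,b}$ satisfies
\begin{equation}\label{twologeq}
\liminf_{n\to\infty}n(\log n)^2\nn{n\alpha-\gamma_1}\nn{n\beta-\gamma_2}=0.
\end{equation}
If $L_{a,b}$ is the line $q\alpha=r\beta+s$, with $q,r,s$ coprime integers, then \eqref{twologeq} holds almost everywhere when $q\gamma_1-r\gamma_2\in\Z$, and almost nowhere otherwise.
\end{thm}

We also recover Gallagher's series. In particular, his dichotomy holds for every shift as soon as $\omega(a,b)<2$.

\begin{thm}\label{gallagher}
Let $a\ne0$.
\begin{enumerate}[(a)]
\item Suppose that \eqref{galseries} diverges, and that $\omega(a,b)<\infty$ or $\gamma=0$. Then almost every point of $L_{a,b}$ is approximable.
\item Suppose that \eqref{galseries} converges and that $\omega(a,b)<2$. Then almost no point of $L_{a,b}$ is approximable.
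\end{enumerate}
\end{thm}

\subsection{Failure of the zero--one law}

One might hope to replace the series in Theorem \ref{exact} by one that does not depend on the point. This is impossible, even without a shift.

\begin{thm}\label{universal}
Let $E\subseteq\R$ be Lebesgue measurable and let $\gamma=0$. There exist $a\ne0$, $b$ and a non-increasing $\psi$ such that the set of $\beta$ for which $(a\beta+b,\beta)$ is approximable differs from $E$ by a null set.
\end{thm}

\subsection{Organisation}

Section \ref{pairs} contains our main technical estimate, a bound for the number of close pairs of approximations that is uniform in the shift. It replaces the effective equidistribution theorem of \cite{CY}. Its only deep input is Weil's bound for Kloosterman sums, which also underlies the theorem of Str\"ombergsson \cite{Str} used there. The two halves of Theorem \ref{exact} are proved in \S\ref{div} and \S\ref{conv}, and the other theorems are deduced in \S\ref{appl}.

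\section{Close pairs of approximations}\label{pairs}

\subsection{Notation and tools}

We parametrise the line by $x=\beta$ and work in a fixed compact interval $\cI$. Implied constants may depend on $a,b,\gamma,\cI$. We write $e(y)=e^{2\pi iy}$. For $v=(n,p)\in\N\times\Z$, put
\[
x_v=\frac{p+\gamma_2}n,\qquad \ell(v)=n(ax_v+b)-\gamma_1=ap+bn-\theta,
\]
where $\theta=\gamma_1-a\gamma_2$. A \emph{triple} is an element $(q,r,s)$ of $\N\times\Z^2$, and it is \emph{primitive} if its entries are coprime. To each triple we attach $\eps$ as in \eqref{resdef}, as well as
\[
\lam(x)=(qa-r)x+(qb-s),\qquad \tau=q\gamma_1-r\gamma_2.
\]
Since $qr'-q'r$ and $qs'-q's$ are integers,
\begin{equation}\label{prop}
\text{two triples with }q\eps'+q'\eps<1\text{ are proportional.}
\end{equation}
We measure the irrationality of the slope and of the line at scale $N$ by
\[
Q_1(N)=\min_{q\in\N}\max\{q,N\nn{qa}\},\qquad Q_2(N)=\min_{q\in\N}\max\{q,N\eps_q\}.
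\]

For $0<\del\le1$, let $\phi_\del$ be a non-negative trigonometric polynomial of degree at most $1/\del$, with coefficients $O(\del)$, such that $\phi_\del(y)\ge1$ whenever $\nn y\le\del$. A multiple of a Fej\'er kernel will do.

\begin{lemma}\label{poisson}
Let $\phi(y)=\sum c_ke(ky)$ be a non-negative trigonometric polynomial. Let $d\le2$, $\xi\in\R^d$, $y\in\R$ and $Y\ge1$, and let $z$ run over the integer points of a cube of side $O(Y)$ in $\R^d$. Then
\[
\sum_z\phi(\xi\cdot z+y)\ll Y^d\sum_{k:\ \max_i\nn{k\xi_i}\le1/Y}|c_k|.
\]
\end{lemma}

\begin{proof}
Majorise the cube by a non-negative Schwartz function of mass $O(Y^d)$ whose Fourier transform is supported in $[-1/Y,1/Y]^d$, and apply Poisson summation.
\end{proof}

We use Weil's bound in its completed form (see \cite[Chapters 11 and 12]{IK}). If $V$ is an interval of length $O(c)$, $k\in\Z$, $y\in\R$ and $\eta>0$, then
\begin{equation}\label{weil}
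\sum_{n\in V,\ (n,c)=1}e(k\bar n/c+yn)\ll_\eta c^{1/2+\eta}(k,c)^{1/2}.
\end{equation}
An estimate of the following type is obtained by the delta method in \cite{SSV}. We include a short proof of the version we need.

\begin{lemma}\label{sl2}
Identify $2\times2$ matrices with $\R^4$. For $\chi\in C_c^\infty(\R^4)$, $Z\in\N$ and $\xi\in\R^4$,
\[
\sum_{M\in\SL_2(\Z)}\chi(M/Z)e(\xi\cdot M)\ll_\chi Z^2\sum_{c\le Z}c^{-4/3}\Bigl(1+\frac Zc\max_i\nn{c\xi_i}\Bigr)^{-1/2}.
\]
\end{lemma}

\begin{proof}
The left side is $\int_0^1e(-\vartheta)\sum_{M\in\Z^4}\chi(M/Z)e(\xi\cdot M+\vartheta\det M)\,d\vartheta$. Use the Farey dissection of order $Z$, writing $\vartheta=k/c+z$ with $|z|\le1/(cZ)$. For fixed $c$ and $z$, the numerators $k$ that occur are those for which $\bar k$ lies in a certain interval modulo $c$, as in Kloosterman's refinement \cite[Chapter 20]{IK}. Poisson summation modulo $c$ turns the sum over $M$ into
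\[
\frac{Z^4}{c^2}\sum_{m\in\Z^4}e\Bigl(-\frac{\bar k\det m}c\Bigr)I\bigl(Z^2z,Z(\xi-m/c)\bigr),
\]
where $I(y,t)=\int\chi(M)e(y\det M+t\cdot M)\,dM$. Since $\det$ is a non-degenerate quadratic form, stationary and non-stationary phase give
\[
I(y,t)\ll(1+|y|)^{-2}\bigl(1+|t|/(1+|y|)\bigr)^{-5}.
\]
The sum over $k$, including the factor $e(-k/c)$, is $O(c^{2/3})$ by \eqref{weil}. With $y=Z^2z$ we have $1+|y|\le2Z/c$, so the sum of $|I|$ over $m$ is
\[
\ll(1+|y|)^{-3/2}\bigl(1+Zc^{-1}\max_i\nn{c\xi_i}\bigr)^{-1/2}.
\]
Integrating over $z$ finishes the proof.
\end{proof}

\subsection{The pair estimate}

Let $K$ be a sufficiently large absolute constant, which we take to be a power of two, and fix $K_0\ge8$. Let $D,N,N'$ be powers of two, with $D$ large, and suppose that
\begin{gather*}
N\ge D^K,\qquad K_0^3N\le N'\le DN,\\
D^{-2}\le\del,\del'\le D^{-1},\qquad (N'/N)D^{1/2}\le H\le D^4.
\end{gather*}
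Let $A,B$ be integers with $1\le B\le N^{1/2}$ and $|B\gamma_2-A|\le N^{-0.49}$. A pair $v=(n,p)$, $v'=(n',p')$ is \emph{degenerate} if $(n,Bp+A)$ and $(n',Bp'+A)$ are parallel. Let $\cN$ count the non-degenerate pairs with $x_v\in\cI$ and
\begin{gather*}
N\le n\le K_0N,\qquad N'\le n'\le K_0N',\qquad nn'|x_v-x_{v'}|\le H,\\
\nn{\ell(v)}\le K_0\del,\qquad\nn{\ell(v')}\le K_0\del'.
\end{gather*}
Put $N_1=N/D^{100}$.

\begin{thm}\label{pairthm}
We have $\cN\ll_{K_0}NN'H\del\del'$ in each of the following cases.
\begin{enumerate}[(I)]
\item $Q_1(N)\ge D^K$, and we count only those $v$ for which $\nn{kx_v}>2/N_1$ whenever $1\le k\le N_1/D$.
\item $Q_1(N')\le D^{1/K}$ and $Q_2(N)\ge D^K$.
\item Some primitive triple has $q\le D^{1/K}$ and $\eps\le D^{1/K}/N'$, and we count only those $v$ for which $|\lam(x_v)|\ge2/N$.
\end{enumerate}
\end{thm}

\begin{proof}
Any quantity that is $O(N^2D^{-4})$ is acceptable, and will be called negligible. Exponents written as $O(1)$ do not depend on $K$.

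\emph{Step 1: the determinant equation.} Put
\[
m=n'-n,\qquad u=p'-p,\qquad h=pn'-p'n=pm-un.
\]
Then $nn'(x_v-x_{v'})=h+\gamma_2m$, and the pair is degenerate exactly when $Bh+Am=0$. Let $\cP$ be the set of all pairs with
\[
N/2\le n\le2K_0N,\qquad N'/2\le n'\le2K_0N',\qquad|h+\gamma_2m|\le2H,
\]
and with $x_v$ within distance $1$ of $\cI$. For these, $n\le m\asymp N'$ and $u\ll m$. Put $G=D^{20}$. Call a pair \emph{tame} if $(h,m)\le G$, and \emph{wild} if it is neither tame nor degenerate.

Given $m$ and $h$ with $(h,m)=d$, the congruence $un\equiv-h\pmod m$ leaves $O(md^{1/10})$ choices for $(n,u)$. Now consider the points $(m,h)\in d\Z^2$ with $m\ll N'$ and $|h+\gamma_2m|\le2H$. If they span the plane, there are $O(N'H/d^2)$ of them. If not, then the non-degenerate ones give distinct non-zero multiples of $d$ as values of
\[
Bh+Am=B(h+\gamma_2m)-(B\gamma_2-A)m\ll N^{2/3},
\]
so there are $O(N^{2/3}/d)$ of those. Summing over $d>G$, the number of wild pairs in $\cP$ is $O(N'^2HG^{-9/10}+N'N^{3/4})$, which is negligible.

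Given $n$ and $n'$, the set $\cP$ contains $O(H+(n,n'))$ pairs. A tame pair has $(n,n')\le G$, so $\cP$ contains $O(NN'(H+\log G))=O(NN'H)$ tame pairs.

Finally, consider degenerate pairs with $(m,u)=g$. There are $O(N'^2/g^2)$ choices for $m$ and $u$. These determine $h$, and determine $n$ modulo $m/g$, which leaves $O(1+gN/N')$ choices for $n$. Summing over $g\le D^{O(1)}$ gives $O(N'^2+NN'\log D)=O(NN'H)$ pairs. Altogether,
\begin{equation}\label{planar}
\#\{(v,v')\in\cP:(m,u)\le D^{O(1)}\}\ll NN'H.
\end{equation}

\emph{Step 2: Cases} (II) \emph{and} (III). Write $a=r_0/q_0+\beta_0$ with $(r_0,q_0)=1$, $q_0\le D^{1/K}$ and $|\beta_0|\le D^{1/K}/N'$. Sort the tame pairs counted by $\cN$ according to the interval $U$, from a partition of $\R$ into intervals of length $D^{-3}$, that contains $u/m$. Both $x_v$ and $x_{v'}$ are within $O(H/N^2)$ of $u/m$, so the intervals that occur have total length $O(1)$. Fix one of them, take $x_0\in U$, and put $b_0=b+\beta_0x_0$. Then
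\[
\ell(v)=r_0p/q_0+nb_0-\theta+O(D^{1/K-3}),
\]
and likewise for $v'$. For $c$ modulo $q_0$, define
\[
\Phi_c(n)=1_{[N,K_0N]}(n)\,\phi_{2K_0\del}(r_0c/q_0+nb_0-\theta),\qquad\Phi=\sum_c\Phi_c.
\]
Define $\Phi'_c$ and $\Phi'$ in the same way from $N'$ and $\del'$. We claim that
\begin{equation}\label{bohr1}
\sum_n\Phi(n)\ll q_0\del N,\qquad\sum_{d\mid n}\Phi(n)\ll\frac{q_0\del ND^{1/K}}d\quad(d\le G),
\end{equation}
and that the analogous bounds hold for $\Phi'$.

By Lemma \ref{poisson}, it suffices to count the multiples $k$ of $q_0$ with $|k|\le D^2$ and $\nn{kdb_0}\le d/N$. A positive such $k$ has $\eps_{kd}\ll D^{23}/N$, which is impossible in Case (II). In Case (III), \eqref{prop} shows that $kd=iq$ and $kdr_0/q_0=ir$ for some $i\in\N$, whence $\nn{kdb_0}=i|\lam(x_0)|$. As $|\lam(x_0)|>1/N$, we get $i<d$. So no positive $k$ exists when $d=1$, and $k\le q$ in general. This proves \eqref{bohr1}.

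The conditions $p\equiv c$ and $p'\equiv c'\pmod{q_0}$ amount to
\begin{equation}\label{hyp}
un\equiv cm-h\pmod{mq_0},\qquad u\equiv c'-c\pmod{q_0}.
\end{equation}
Hence the number of pairs attached to $U$ is at most
\[
\sum_{c,c'}\ \sum_{m,h}\ \sum_n\Phi_c(n)\Phi'_{c'}(n+m)\sum_{u}\phi_{|U|/q_0}\Bigl(\frac u{mq_0}-\frac{x_0}{q_0}\Bigr).
\]
Here $(h,m)\le G$ and $|h+\gamma_2m|\le H$, and $u$ runs over the solutions of \eqref{hyp} modulo $mq_0$. Expand the last factor in its Fourier series.

The constant term is $O(|U|/q_0)$. Fix $n,n',c,c'$ and put $d=(n,n')$. Then $h$ lies in one class modulo $q_0d$, and each such $h$ gives $d$ values of $u$. By \eqref{bohr1}, the constant term therefore contributes
\begin{align*}
&\ll\frac{|U|}{q_0}\sum_{(n,n')\le G}\Phi(n)\Phi'(n')\Bigl(\frac H{q_0}+(n,n')\Bigr)\\
&\ll|U|NN'\del\del'(H+D^{3/K}\log G)\ll|U|NN'H\del\del'.
\end{align*}

For a frequency $j$ with $0<|j|\le D^4$, expand $\Phi_c$ and $\Phi'_{c'}$ as well, and detect the second congruence in \eqref{hyp} by additive characters. With $c_1=mq_0$ and $h_1=cm-h$, we are left with sums
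\[
\sum_{n\in V}e(yn)\sum_{\substack{u\bmod c_1\\ un\equiv h_1\ (c_1)}}e(u^*u/c_1),
\]
where $V$ is an interval of length $O(c_1)$ and $u^*\equiv j\pmod m$. Both $(u^*,c_1)$ and $(h_1,c_1)$ are at most $D^{O(1)}$. If $(n,c_1)=f$, then the inner sum vanishes unless $f$ divides $h_1$ and $u^*$. In that case it equals
\[
f\,e\Bigl(\frac{(u^*/f)(h_1/f)\overline{(n/f)}}{c_1/f}\Bigr).
\]
By \eqref{weil}, the double sum is $O(D^{O(1)}N^{0.51})$. Summing over all the other variables gives $O(D^{O(1)}N^{1.51})$, which is negligible. This settles Cases (II) and (III).

\emph{Step 3: Case} (I). Put $X=D^{100}$ and $Y=XD^3$. Call a pair \emph{skew} if $|kn+k'n'|\ge ND^{-40}$ for all integers $k,k'$, not both zero, of size at most $D^2$. The number of tame pairs that are not skew is $O(D^4N^2D^{-40}(H+G))$, which is negligible. It remains to count skew pairs.

The point $x_v$ lies in a Farey interval $[p_1/n_1,p_2/n_2)$ of order $N_1$, and our hypothesis on $v$ forces $n_1,n_2>N_1/D$. Let $\cM\subset\SL_2(\Z)$ be the set of matrices
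\[
M=\begin{pmatrix}n_1&n_2\\p_1&p_2\end{pmatrix}
\]
that arise in this way. Their entries are $O(N_1)$, so $\#\cM\ll N_1^2$. Let $\zeta_M\in[0,1)^2$ be congruent to $(-\gamma_2n_2,\gamma_2n_1)$ modulo $\Z^2$. Treating vectors as columns, write
\[
(n,p+\gamma_2)=My,\quad(n',p'+\gamma_2)=My',\quad y=z+\zeta_M,\quad y'=z'+\zeta_M.
\]
Then $z,z'\in\Z^2$, and we call $(z,z')$ the coordinates of the pair in $M$. We have $y_1,y_2\ge0$ and $|\det(y,y')|\le H$. Also $|y|\ll XD$ and $y'=(n'/n)y+O(H/X)$, so $|y|,|y'|\le Y$.

Put $\omega_M=(n_1/2N_1,n_2/2N_1,\zeta_M)$, and divide $[0,1)^4$ into cubes $\cC$ of side $Y^{-2}$. Let $\cC(M)$ be the cube containing $\omega_M$. Let $\cZ_\cC$ be the set of coordinates $(z,z')$ of all the skew pairs counted by $\cN$ whose matrix belongs to $\cC$.

Suppose that we read $(z,z')\in\cZ_\cC$ in any other matrix $M\in\cM$ of the same cube. Then $y$ and $y'$ move by $O(Y^{-2})$, the integers $n$ and $n'$ move by $O(N_1/Y)$, and the determinant moves by $O(1/Y)$. We thus obtain a pair in $\cP$ that is skew up to a factor $2$, and for which $(m,u)=\gcd(z'-z)\ll Y$. Its point $x_v$ is within $N_1^{-2}$ of the Farey interval of $M$, so each pair arises from at most three matrices. By \eqref{planar},
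\[
\sum_{M\in\cM}\#\cZ_{\cC(M)}\ll NN'H.
\]
Now insert the majorant $\phi_{K_0\del}(\ell(v))\phi_{K_0\del'}(\ell(v'))$ and expand it. The zero frequency contributes $O(NN'H\del\del')$. It therefore suffices to prove, for each $(k,k')\ne(0,0)$ with $|k|,|k'|\le D^2$, that
\begin{equation}\label{goal}
\sum_{M\in\cM}|\Theta_{\cC(M)}(M)|\ll N^2D^{-4},
\end{equation}
where
\[
\Theta_\cC(M)=\sum_{(z,z')\in\cZ_\cC}e\bigl((b,a)M(kz+k'z')\bigr).
\]

We need two facts about $\cZ_\cC$, which we verify by reading it in one fixed matrix of the cube. First,
\[
\#\cZ_\cC\ll Y^2D^4.
\]
Indeed, if $z'-z=gt$ with $t$ primitive, then $z$ lies on one of $O(H/g+1)$ lines parallel to $t$, and each line offers $O(Y/|t|)$ points. Summing over $|t|\ll Y/g$ and over $g$ gives $O(Y^2(H+\log Y))$.

Second, $kz+k'z'$ takes each value $O(Y)$ times on $\cZ_\cC$. Indeed, this value determines $t=ky+k'y'$, and skewness gives $|t|\gg XD^{-40}$. Since $|\det(y,t)|$ and $|\det(y',t)|$ are at most $2D^6$, both $z$ and $z'$ are confined to a strip of width less than $1$. One of the two determines the other, and the claim follows.

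Majorise the indicator function of $\cC$ by a product $\Psi_\cC$ of four translates of $\phi_{Y^{-2}}$. Then $\sum_\cC\Psi_\cC\ll1$. Fix a non-negative $\chi\in C_c^\infty(\R^4)$, depending only on $\cI$, with $\chi(M/N_1)\ge1$ on $\cM$. We have
\[
\sum_{M\in\cM}|\Theta_{\cC(M)}(M)|^2\le\sum_\cC\sum_{M\in\SL_2(\Z)}\chi(M/N_1)\Psi_\cC(\omega_M)|\Theta_\cC(M)|^2.
\]
Expand the square. By our two facts, the terms in which the two values of $kz+k'z'$ agree contribute $O(N_1^2Y^3D^4)$.

In the other terms, expand $\Psi_\cC$ too. Modulo $1$, the vector $\omega_M$ is linear in $n_1$ and $n_2$, and does not involve $p_1$ or $p_2$. We therefore obtain $D^{O(1)}$ sums of the form in Lemma \ref{sl2}, with bounded coefficients. In each of them, $p_1$ or $p_2$ has coefficient $ja$, for an integer $j$ with $0<|j|\le D^{O(1)}$. If $c\le D^{K/4}$ then $N\nn{cja}\ge D^K$, because $Q_1(N)\ge D^K$. Hence each sum is $O(N_1^2D^{-K/12})$, and these terms contribute $O(N_1^2)$ in total.

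By Cauchy--Schwarz, the left side of \eqref{goal} is $O(N_1^2Y^{3/2}D^2)$, which is $O(N^2D^{-43})$. This completes the proof.
\end{proof}

\section{The divergence theory}\label{div}

Let $W$ be the set of $x$ for which $(ax+b,x)$ is approximable, and let $\fS(x)$ be the series in Theorem \ref{exact}. In this section we show that almost every $x\in\cI$ with $\fS(x)=\infty$ lies in $W$.

\subsection{Overview}

The approximations come from two sources.
\begin{enumerate}
\item \textbf{One rational line.} The approximations that follow a nearby rational line form a one-parameter family of scales. Their density varies with $x$, so we treat them by a pointwise version of the ubiquity method of \cite{BDV}.
\item \textbf{The bulk.} The other approximations form a two-parameter family. As in \cite{CY}, we prune to separated intervals, and only pairs at nearly equal scales are then difficult. These are handled by Theorem \ref{pairthm}. Degenerate pairs are removed by a coprimality condition involving a rational approximation to the shift, a device that goes back to Schmidt \cite{Sch} and is developed in \cite{CT}.
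\end{enumerate}

\subsection{Intervals and resonances}

If $\sum\psi(n)=\infty$, then by Sz\"usz's inhomogeneous Khintchine theorem \cite{Szu} almost every $x$ satisfies $\nn{nx-\gamma_2}<\psi(n)$ infinitely often, so $W$ has full measure. Also $\fS(x)=\infty$ for every $x$, as $w_n\gg1$. So Theorem \ref{exact} holds in this case. In \S\ref{div} and \S\ref{conv} we may therefore assume that $\sum\psi(n)<\infty$, and hence that $\psi(n)\le1/n$ for large $n$. Extend $\psi$ to a non-increasing function of a real variable. We shall often use that $t/(y+q\sqrt t)$ is increasing in $t$. Put
\[
\rho(v)=\frac{\psi(n)}{\nn{\ell(v)}+\sqrt{\psi(n)}},\qquad c_a=\frac1{2+2|a|}.
\]

\begin{lemma}\label{intervals}
If $|x-x_v|\le c_a\rho(v)/n$, then $n$ solves \eqref{main} at $(ax+b,x)$. Conversely, the $x$ with $|x-x_v|\le1/(2n)$ at which $n$ solves \eqref{main} have measure $O(\rho(v)/n)$.
\end{lemma}

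\begin{proof}
With $z=n(x-x_v)$, the left side of \eqref{main} is $\nn z\nn{az+\ell(v)}$. This gives the first assertion, since $\rho(v)\le\sqrt{\psi(n)}$. For the second, we have $|z||az+y|<\psi(n)$ for one of $O(1)$ numbers $y\equiv\ell(v)\pmod1$. The smaller of the two factors is less than $\sqrt{\psi(n)}$, and the larger is $\gg|y|$. So the smaller is $O(\rho(v))$.
\end{proof}

For any triple, we have the identity
\begin{equation}\label{ident}
q\ell(v)=rp+sn+n\lam(x_v)-\tau.
\end{equation}
For resonant $n$, we have $\psi(n)w_n=\psi(n)\log(q+n\eps)+F_n(x)$, where
\[
F_n(x)=\frac{\psi(n)}{\nn{n\lam(x)-\tau}+q\sqrt{\psi(n)}}.
\]

A \emph{resonance} is the triple attached to some resonant $n$. Its \emph{range} consists of the $n>32$ in $[q^{5/3},\eps^{-5/4}]$. The ranges are disjoint, and we order the resonances accordingly. By \eqref{prop}, consecutive resonances satisfy
\begin{equation}\label{growth}
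q'>1/(2\eps)\ge q^{4/3}/2.
\end{equation}
In particular, no integer in $(\eps^{-5/4},(2\eps)^{-5/3})$ is resonant. When $\eps>0$, we have
\begin{equation}\label{sublevel}
|\{x\in\cI:|\lam(x)|\le\kappa\eps\}|\ll\kappa\qquad(\kappa>0).
\end{equation}
So by \eqref{growth} and Borel--Cantelli, almost every $x$ is \emph{regular}, in the following sense: for each $\eta>0$, all but finitely many resonances satisfy $|\lam(x)|\ge\eps q^{-\eta}$.

Finally, let $0<|\lam|\le1/2$ and $t>0$. Splitting the sum into runs on which $n\lam$ increases or decreases by at most $1$, we find that
\begin{equation}\label{kron}
\sum_{N/2\le n\le2N}\frac t{\nn{n\lam-\tau}+q\sqrt t}\ll(N|\lam|+1)\Bigl(\frac{t\log N}{|\lam|}+\sqrt t\Bigr).
\end{equation}

\subsection{Approximations along a rational line}

A \emph{$j$-cell} is a half-open dyadic interval of length $2^{-\lfloor j/10\rfloor}$.

\begin{lemma}\label{ubiq}
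Let $c_0>0$, and for $j\in\N$ let $\mu_j:\R\to[0,1]$ be constant on $j$-cells. In each $j$-cell $U$ with $\mu_j(U)>0$, choose at least $c_02^j|U|$ points that are $2^{-j}$-separated, and surround them by intervals of radius $2^{-j}\mu_j(U)$. Let $\Omega_j$ be the union of all these intervals. Then almost every $x$ with $\sum_j\mu_j(x)=\infty$ lies in infinitely many $\Omega_j$.
\end{lemma}

\begin{proof}
Let $E$ be the set where the series diverges, let $I$ be a dyadic interval, and let $j_0$ be large. For $j\ge j_0$, put $\nu_j=\mu_j$ at the points of $I$ where $\sum_{j_0\le i\le j}\mu_i\le2$, and $\nu_j=0$ elsewhere. Then $\nu_j$ is constant on $j$-cells. The sum $\sum\nu_j$ is at most $2$ everywhere, and at least $1$ on $E\cap I$.

Form $E_j\subseteq\Omega_j$ by keeping only the cells with $\nu_j>0$, discarding the points within $2^{-j}$ of the ends of a cell, and halving the radii. Then $f=\sum1_{E_j}$ satisfies $|E\cap I|\ll\int f\ll|I|$.

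Let $i<j$. In a $j$-cell $U$, the set $E_i$ consists of $O(2^i|U|+1)$ intervals, and such an interval $V$ meets $E_j$ in measure $O(\nu_j(U)(|V|+2^{-j}))$. Hence
\[
|E_i\cap E_j|\ll\int_{E_i}\nu_j+(2^{i-j}+2^{-0.9j})\int\nu_j.
\]
Summing gives $\int f^2\ll|I|$. By Cauchy--Schwarz,
\[
\Bigl|I\cap\bigcup_{j\ge j_0}\Omega_j\Bigr|\gg|E\cap I|^2/|I|.
\]
It follows that, for every $j_1$, the set $E\setminus\bigcup_{j\ge j_1}\Omega_j$ has no point of density, and so is null.
\end{proof}

\begin{lemma}\label{plane}
Let $N$ be large, let $(q,r,s)$ be primitive with $q\ll N^{3/5}$, and let $k\in\Z$. Let $V\subseteq[N,2N]$ be an interval of length $M\ge N^{0.95}$, and let $U\subseteq\cI$ be an interval of length $\gg N^{-1/5}$. For $x$ in a subset of $U$ of measure at least $|U|/2$, there is a $v$ with
\[
n\in V,\qquad rp+sn\equiv k\pmod q,\qquad|x-x_v|\ll q/(MN).
\]
\end{lemma}

\begin{proof}
The lattice $\Gamma=\{(n,p):q\mid rp+sn\}$ has index $q$ in $\Z^2$. Fix a small $\kappa>0$, and discard those $x$ for which $\Gamma$ has a non-zero point with $|n|\le\kappa M/2$ and $|nx-p|\le2q/M$. A convex set of area $\Delta$ and diameter $d$ contains $O(\Delta/q+d+1)$ points of $\Gamma$. Summing over dyadic ranges $n\asymp n_0$, the discarded part of $U$ has measure
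\[
\ll\sum_{n_0\le\kappa M}\frac q{Mn_0}\Bigl(\frac{n_0^2|U|}q+n_0\Bigr)\ll\kappa|U|+\frac qM\log N.
\]
This is at most $|U|/2$ if $\kappa$ is small and $N$ is large. For the remaining $x$, Minkowski's second theorem shows that each coset of $\Gamma$ meets every translate of the region $|n|\le M/2$, $|nx-p|\le2q/(\kappa M)$.
\end{proof}

\begin{prop}\label{resprop}
Let $C\ge1$. Almost every $x\in\cI$ for which the sum of $F_n(x)$, over resonant $n$ with $n|\lam(x)|\le C$, diverges lies in $W$.
\end{prop}

\begin{proof}
Fix a small $c_0>0$. For a $j$-cell $U$, let $\mu_j(U)$ be the largest $\mu\in(0,1]$ such that $U$ contains at least $c_02^j|U|$ points $x_v$, which are $2^{-j}$-separated and satisfy
\[
n\ge2^{j/3},\qquad c_a\rho(v)/n\ge\mu2^{-j}.
\]
If there is no such $\mu$, put $\mu_j(U)=0$. By Lemmas \ref{intervals} and \ref{ubiq}, it suffices to prove that $\sum\mu_j(x)=\infty$ whenever $x$ is a regular interior point of $\cI$ at which our sum diverges. Fix such an $x$. We may ignore finitely many $n$.

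For a given resonance and $n|\lam(x)|\le C$, we have $F_n(x)=f(n)$, where
\[
f(n)=\frac{\psi(n)}{|n\lam(x)-\tau'|+q\sqrt{\psi(n)}}
\]
and $\tau'$ is one of $O_C(1)$ numbers congruent to $\tau$ modulo $1$. Fix $\tau'$. A \emph{window} is an interval $V\subseteq[N,2N]$ of length $M\ge N^{0.95}$, where $q^{5/3}\ll N\ll\eps^{-5/4}$. Define
\[
\psi_V=\psi(\sup V),\quad d_V=\sup_{n\in V}|n\lam(x)-\tau'|,\quad m(V)=\frac{M\psi_V}{d_V+q\sqrt{\psi_V}}.
\]
Attach to $V$ the integer $j$ with $2^j\le MN/q<2^{j+1}$. We claim that
\begin{equation}\label{mass}
\mu_j(x)\gg\min\{1,m(V)\}.
\end{equation}
The $j$-cell $U$ containing $x$ satisfies $N^{-1/5}\ll|U|\ll N^{-0.135}$. Lemma \ref{plane}, with $k=\tau-\tau'$, supplies $\gg2^j|U|$ points $x_v\in U$ that are $2^{-j}$-separated and have $n\in V$. By regularity,
\[
n|\lam(x_v)-\lam(x)|\ll N\eps|U|\ll M|\lam(x)|\ll d_V.
\]
So \eqref{ident} gives $\nn{\ell(v)}\ll d_V/q$, and hence $\rho(v)/n\gg2^{-j}m(V)$. This proves \eqref{mass}.

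Next, we bound the sum of $f(n)$ over the range of the resonance by masses of windows. Put $n_*=\tau'/\lam(x)$; if $\lam(x)=0$, only the first of the following three cases occurs.

\emph{Terms with $|n-n_*|>n_*/4$.} Here $|n-n_*|\ge n/5$. If $N$ is a power of two, then by monotonicity the terms of this kind with $2N\le n<4N$ contribute $O(m([N,2N]))$.

\emph{Terms with $M_0<|n-n_*|\le n_*/4$.} Here $M$ runs over the numbers $n_*2^{-i}\ge n_*^{0.95}$ with $i\ge2$, and $M_0$ is the least of them. Put $V_M=[n_*-2M,n_*-M]$. The terms with $M/2<|n-n_*|\le M$ contribute $O(m(V_M))$.

\emph{Terms with $|n-n_*|\le M_0$.} Put $\psi_0=\psi(n_*-M_0)$. A dyadic decomposition bounds these terms by a constant times
\[
\sqrt{\psi_0}+\frac{M_0\psi_0}{M_0|\lam(x)|+q\sqrt{\psi_0}}\log n_*.
\]
The fraction is $O(m(V_M))$ for each of the $\gg\log n_*$ values of $M$. Moreover $\sqrt{\psi_0}\ll q^{-5/6}$, which is summable over the resonances.

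The windows that we have used therefore have infinite total mass. For a fixed resonance and a fixed $\tau'$, their values of $MN$ lie in two geometric progressions, and $q\ll2^j\ll\eps^{-3}$. By \eqref{growth}, each $j$ is attached to $O_C(1)$ windows in all. Now \eqref{mass} gives $\sum\mu_j(x)=\infty$.
\end{proof}

\subsection{The bulk of the approximations}

From now on in this section, $N$ and $N'$ are powers of two. For $C\ge1$, let $q_C(N)$ be the least $q\in\N$ with $\eps_q\le C/N$. The corresponding triple is primitive. Put
\[
\Lambda_C(N)=\log_2\min\{q_C(N),N\},\qquad\Sigma_C=\sum_NN\psi(N)\Lambda_C(N).
\]

\begin{prop}\label{bulk}
If $\Sigma_C=\infty$ for every $C\ge1$, then almost every $x\in\cI$ lies in $W$.
\end{prop}

\begin{proof}
By the Lebesgue density theorem, it suffices to show that $|W\cap J|\gg|J|$, uniformly over intervals $J\subseteq\cI$. Let $K_0$ be a large absolute constant that is a power of two. Let $C$ be large in terms of $J$, and write $\Lambda=\Lambda_C$. Since $q_{K_0C}(K_0N)=q_C(N)$ and $\sum N\psi(N)<\infty$, the divergence of $\Sigma_{K_0C}$ gives
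\begin{equation}\label{divsum}
\sum_NN\psi(K_0N)\Lambda(N)=\infty.
\end{equation}
In particular, the non-decreasing function $\Lambda$ tends to infinity. We only consider $N$ that are large in terms of $J$ and $C$.

\emph{Step 1: choice of scales.} Let $S_0$ be the largest power of two with $KS_0<\Lambda(N)$. For at least one $S\in\{S_0,S_0/K^2,S_0/K^4\}$, neither $Q_1(N)$ nor $Q_2(N)$ lies in $(D^{1/K},D^K)$, where $D=2^S$. Fix such an $S$. Then $S\asymp\Lambda(N)$ and $D^K<\min\{q_C(N),N\}$, and $N$ is of one of three types:
\[
\text{(I) }Q_1\ge D^K;\qquad\text{(II) }Q_1\le D^{1/K},\ Q_2\ge D^K;\qquad\text{(III) }Q_2\le D^{1/K}.
\]

Group the $N$ into \emph{blocks} $[2^T,2^{1.01T})$, where $T=1.01^i$. By \eqref{prop}, on each block $\Lambda$ takes at most one value below $T/2$. Hence $S$ takes $O(1)$ values on each block. We may therefore discard some $N$, while preserving \eqref{divsum}, so that $S$ and the type are constant on each block and only one class of $i$ modulo $20$ occurs.

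For each block, Dirichlet's theorem gives coprime integers $A,B$ with $1\le B\le2^{T/2}$ and $|B\gamma_2-A|\le2^{-T/2}$. Put $\theta_*=\theta+aA/B$. A power of two $\del\in[D^{-2},D^{-1}]$ is \emph{admissible} if no rational with denominator at most $D^{1/10}$ has its distance from $\theta_*$ in $[\del/2,2K_0\del]$. At most one such rational lies within $2K_0/D$ of $\theta_*$, so all but $O(1)$ of the $S+1$ values of $\del$ are admissible. A \emph{layer} is a pair $(N,\del)$ with $N$ retained and $\del$ admissible. Its \emph{scale} is $\sigma=1/(N^2\del)$.

\emph{Step 2: the sets.} Fix a layer, and put $N_1=N/D^{100}$. By \eqref{prop}, at most one primitive triple has $q\le D^2$ and $\eps\le N^{-1/3}$. If it exists, then $\eps>C/N$, because $D^2<q_C(N)$. Call $x\in J$ \emph{good} if the following conditions hold.
\begin{enumerate}[(i)]
\item $|\lam(x)|\ge3/N$ for that triple, if it exists.
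\item $\nn{kx}>3/N_1$ for $1\le k\le N_1/D$.
\item No non-zero $(k,m,l)\in\Z^3$ satisfies
\[
|k|\le\frac1{10\del},\qquad|ka+m|\le\frac{N\del}{10},\qquad|(ka+m)x+kb+l|\le\frac1{10N}.
\]
\end{enumerate}
Condition (i) fails on a set of measure $O(1/C)$, by \eqref{sublevel}, and (ii) fails on a set of measure $o(1)$. In (iii), each of the at most $9N/100$ pairs $(k,m)$ with $|ka+m|\ge1/|J|$ excludes measure at most $0.6|J|/N$. The pairs with $N^{-1/2}\le|ka+m|<1/|J|$ exclude $O_J(D^2N^{-1/2})$ in total. A solution with $|ka+m|<N^{-1/2}$ makes $(k,-m,-l)$ a multiple of the triple in (i), and contradicts (i). So the good points have measure at least $|J|/2$.

Condition (iii) says that the dual of the unimodular lattice
\[
\bigl\{\bigl(n/N,\ N\del(nx-p),\ (ap+bn-p_1)/\del\bigr):n,p,p_1\in\Z\bigr\}
\]
has no non-zero vector of supremum norm at most $1/10$. By Mahler's transference theorem \cite[Chapter VIII]{Cas}, the lattice itself has covering radius $O(1)$. If $K_0$ is large enough, then for every good $x$ there is thus a $v$ with
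\begin{equation}\label{box}
N\le n\le K_0N,\qquad\del\le\{\ell(v)\}\le K_0\del,\qquad|x_v-x|\le K_0\sigma,
\end{equation}
where $\{\cdot\}$ denotes the fractional part.

Put $g(v)=(n,Bp+A)$. We claim that only $o(1/\sigma)$ of these $v$ have $g(v)>D^{1/10}$. The condition $d\mid g(v)$ confines $v$ to one class modulo $d$, so the values $d>D^3$ account for $O(N^2D^{-3})$ points. For $d\le D^3$, Lemma \ref{poisson} bounds the number of points by a constant times
\[
\frac{N^2\del}{d^2}\bigl(1+\#\{1\le k\le D^2:\eps_{kd}\le d/N\}\bigr).
\]
In types (I) and (II) the set here is empty. In type (III), the triple in (i) has $q\le D^{1/K}$. Then \eqref{prop} gives $kd=iq$ with $i\eps\le d/N$, so that $i\le d$ and $k\le q$. Summing over $d>D^{1/10}$ proves the claim.

We can now select a set $\cV(N,\del)$ of $\asymp|J|/\sigma$ points $v$ with the following properties. Each satisfies $g(v)\le D^{1/10}$, and satisfies \eqref{box} for some good $x$. The $x_v$ are $\sigma$-separated, and lie in $J$ at distance at least $\sigma$ from its ends. Put $\mu=cN\psi(K_0N)$, with $c>0$ small, and let $\Omega(N,\del)$ be the union of the intervals of radius $\mu\sigma$ about the $x_v$. By Lemma \ref{intervals}, a point lying in infinitely many of these sets belongs to $W$. Moreover
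\[
|\Omega(N,\del)|\asymp\mu|J|,\qquad\sum_{\text{layers}}\mu=\infty,
\]
the latter by \eqref{divsum}.

\emph{Step 3: the critical case.} Two layers form a \emph{critical} pair if they lie in the same block and, in some order,
\[
N'\ge K_0^3N,\qquad\del'\le\del,\qquad S^{-2}\le\sigma/\sigma'\le S^2.
\]
This implies that $N'\le DN$. We first show that no pair $(v,v')\in\cV\times\cV'$ is degenerate. Suppose that one is, and put $g=g(v)$ and $g'=g(v')$. Then $g'(n,Bp+A)=g(n',Bp'+A)$. Hence $g'/g\ge K_0^2$ and
\[
-(g'-g)\theta_*=g'\ell(v)-g\ell(v')\equiv g'\{\ell(v)\}-g\{\ell(v')\}\pmod1.
\]
The last expression lies in $[g'\del/2,K_0g'\del]$. Dividing by $g'-g\in[g'/2,g']$, we contradict the admissibility of $\del$.

Put $R=\max\{2\mu\sigma,2\mu'\sigma',S^{-8}\sigma\}$ and $H=K_0^2NN'R$. The hypotheses of Theorem \ref{pairthm} hold, the restrictions on $v$ being supplied by (i), (ii) and \eqref{box}. So there are $O(R/(\sigma\sigma'))$ pairs with $|x_v-x_{v'}|\le R$, and
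\begin{equation}\label{crit}
|\Omega\cap\Omega'|\ll\min\{\mu\sigma,\mu'\sigma'\}\frac R{\sigma\sigma'}\ll\mu\mu'+S^{-8}\mu'.
\end{equation}
Each layer belongs to $O(S\log S)$ critical pairs. Also, for given $N$ and $N'$, only $O(S\log S)$ of the $\asymp S^2$ pairs $(\del,\del')$ are critical.

\emph{Step 4: the non-critical case.} For any two layers with $\sigma'\le\sigma$, separation gives
\begin{equation}\label{noncrit}
|\Omega\cap\Omega'|\ll\frac{|J|}\sigma\Bigl(\frac{\mu\sigma}{\sigma'}+1\Bigr)\mu'\sigma'=|J|\Bigl(\mu\mu'+\mu'\frac{\sigma'}\sigma\Bigr).
\end{equation}
Fix $(N',\del')$, in the block with parameter $T$. We check that the sum of $\sigma'/\sigma$, over its non-critical partners with $\sigma\ge\sigma'$, is $O(1)$.
\begin{itemize}
\item Earlier blocks contain $O(T^2)$ layers, each with $\sigma'/\sigma\le2^{-T/5}$.
\item In the same block there are at most $S+1$ layers of each scale, so those with $\sigma/\sigma'>S^2$ contribute $O(1/S)$.
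\item There are $O(1)$ layers of each scale with $K_0^{-3}<N'/N<K_0^3$.
\item The remaining partners have $N<N'$ and $\del<\del'$, and for these the sum of $\sigma'/\sigma=(N/N')^2(\del/\del')$ converges geometrically.
\end{itemize}

Let $\Sigma$ be the sum of $\mu$ over the layers with $N$ below a large bound. As $S\to\infty$, we may assume that $(\log S)/S\le|J|$ on every block. Summing \eqref{crit} and \eqref{noncrit} over pairs of these layers gives
\[
\sum|\Omega\cap\Omega'|\ll|J|\Sigma^2+\Sigma,\qquad\text{while}\qquad\sum|\Omega|\gg|J|\Sigma.
\]
By the divergence Borel--Cantelli lemma \cite[Proposition 2]{BDV}, the limit superior of the sets $\Omega$ has measure at least $\limsup(\sum|\Omega|)^2/\sum|\Omega\cap\Omega'|$. Hence $|W\cap J|\gg|J|$.
\end{proof}

\subsection{Proof of the divergence half of Theorem \ref{exact}}

By Proposition \ref{bulk}, we may assume that $\Sigma_C<\infty$ for some $C$. Let $x\in\cI$, and consider the terms of $\fS(x)$ with $N\le n<2N$, for large $N$. At most one resonance occurs among them.

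If $q_C(N)\le N^{3/5}$, then all these $n$ are resonant, with $q=q_C(N)$ and $\eps\le C/N$. Thus $\log(q+n\eps)\ll_C\Lambda_C(N)+1$ and $n|\lam(x)|\ll C$.

Otherwise $\Lambda_C(N)\gg\log N$. The logarithmic parts of the terms then sum to $O(N\psi(N)\Lambda_C(N))$. By \eqref{kron}, the $F_n(x)$ with $n|\lam(x)|>1$ sum to $O(N\psi(N)\log N+N^{-3/10})$.

Consequently, for a suitable $C'$, all of $\fS(x)$ converges except possibly the sum of $F_n(x)$ over resonant $n$ with $n|\lam(x)|\le C'$. Proposition \ref{resprop} completes the proof. \qed

\section{The convergence theory}\label{conv}

We now show that almost no $x\in\cI$ with $\fS(x)<\infty$ lies in $W$. We may assume that such an $x$ exists. For a large power of two $N$, let $E_N$ be the set of $x\in\cI$ at which \eqref{main} has a solution $n\in[N,2N)$. Call $N$ \emph{plain} if no $q\le N^{0.55}$ has $\eps_q\le N^{-0.9}$.

Let $N$ be plain. For $\del\ge N^{-0.55}$, Lemma \ref{poisson} shows that $O(N^2\del)$ of the relevant $v$ have $\nn{\ell(v)}\le\del$. By Lemma \ref{intervals} and a dyadic decomposition,
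\[
|E_N|\ll N\psi(N)\log N+N^{0.45}\sqrt{\psi(N)}\ll N\psi(N)\log N+N^{-0.05}.
\]
On the other hand, $w_n\gg\log N$ for $N/2\le n\le N$, at every point. Hence the sum of $|E_N|$ over plain $N$ converges, and these $N$ may be ignored.

If $N$ is not plain, then all $n\in[N/2,2N]$ are resonant, with a common triple for which $q\le N^{0.55}$ and $\eps\le N^{-0.9}$. Put $\tilde\psi(n)=\psi(n)+\eps^2$, and define $\tilde F_n$ by using $\tilde\psi$ in place of $\psi$ in $F_n$. Let
\[
R_N(x)=\sum_{N/2\le n\le2N}\bigl(\tilde\psi(n)\log2q+\tilde F_n(x)\bigr).
\]
The function $t/(y+q\sqrt t)$ is subadditive in $t$. So for regular $x$ and large $N$, \eqref{kron} with $t=\eps^2$ shows that replacing $\psi$ by $\tilde\psi$ has increased this sum by only $O(N^{-1/2})$. Thus $\sum_NR_N(x)<\infty$ for almost every $x$ with $\fS(x)<\infty$.

\begin{lemma}\label{local}
Suppose that $N$ is not plain, and let $U$ be an interval of length $q/N$ that meets $\cI$. Then $|E_N\cap U|\ll|U|R_N(x)$ for every $x\in U$.
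\end{lemma}

\begin{proof}
By Lemma \ref{intervals}, it suffices to bound the sum of $\rho(v)/n$ over the $v$ with $N\le n<2N$ and $|x_v-x|\ll q/N$. Split the values of $n$ into runs of $q$ consecutive integers. Within a run, each residue class of $rp+sn$ modulo $q$ occurs $O(q)$ times.

Let $n_0$ be one of the $q$ integers immediately preceding the run. Then $n\lam(x_v)=n_0\lam(x)+O(q\eps)$, and $\eps\le\tilde\psi(n_0)^{1/2}$. By \eqref{ident}, the sum of $\rho(v)$ over the run is
\[
\ll q\sum_{k\bmod q}\frac{\tilde\psi(n_0)}{\nn{(k+n_0\lam(x)-\tau)/q}+\tilde\psi(n_0)^{1/2}}\ll q^2\bigl(\tilde\psi(n_0)\log2q+\tilde F_{n_0}(x)\bigr).
\]
Average over $n_0$, and then sum over the runs.
\end{proof}

For $C,\eta>0$, let $E$ be the set of $x\in\cI$ with $\sum_NR_N(x)\le C$. Let $E'$ be the set of $x\in E$ such that $|E\cap U|\ge|U|/2$ for every interval $U\ni x$ of length at most $\eta$. For large non-plain $N$, partition $\R$ into intervals $U$ of length $q/N$. Lemma \ref{local} gives
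\[
|E_N\cap E'|\ll\sum_{U\cap E'\ne\emptyset}|U|\inf_UR_N\le2\int_ER_N.
\]
The right side is summable over $N$, so $W\cap E'$ is null by Borel--Cantelli. Now let $\eta\to0$, using the Lebesgue density theorem, and then let $C\to\infty$. This completes the proof of Theorem \ref{exact}. \qed

\section{Consequences of the exact law}\label{appl}

\begin{proof}[Proof of Theorem \ref{twologs}]
Let $c>0$, and take $\psi(n)=c/(n\log^2n)$ for large $n$. Suppose that $(a,b)\notin\Q^2$. If there are finitely many resonances, then $w_n=\log n$ for all large $n$. Otherwise, infinitely many of the gaps $(\eps^{-5/4},(2\eps)^{-5/3})$ contribute $\gg c$ each to the series. In both cases the series diverges everywhere, and we let $c\to0$.

If the line is rational, then every large $n$ is resonant, with $\eps=0$ and $\lam=0$. So $\psi(n)w_n\asymp\sqrt{\psi(n)}$ if $\tau\in\Z$, and $\psi(n)w_n\asymp\psi(n)$ otherwise. The series diverges in the first case and converges in the second.
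\end{proof}

\begin{proof}[Proof of Theorem \ref{gallagher}]
As before, we may assume that $\psi(n)\le1/n$ for large $n$.

(a) If $\omega(a,b)<w<\infty$, then $q+n\eps\gg n^{1/(w+1)}$ for resonant $n$. Hence $w_n\gg\log n$, and the series diverges.

Now let $\gamma=0$. By partial summation, it suffices to show that $\sum_{n\le N}w_n\gg N\log N$ for large $N$. This is clear unless some resonant $n\in[N/2,N]$ has $q+n\eps\le N^{1/10}$. In that case every $n\in[N^{1/2},N]$ is resonant with the same triple, and
\[
w_n\ge\bigl(\nn{n\lam(x)}+N^{-3/20}\bigr)^{-1}.
\]
For each dyadic $\del\in[N^{-3/20},1]$, the pigeonhole principle gives $\gg N\del$ such $n$ with $\nn{n\lam(x)}\le\del$. Summing over $\del$ gives the required bound.

(b) The logarithmic parts of the series converge. Let $x$ be regular. For some $\eta\in(0,1)$, all but finitely many resonances satisfy $|\lam(x)|\ge q^{-2+\eta}$. Consider the resonant $n\in[N,2N)$. If $N|\lam(x)|\ge1$, then \eqref{kron} bounds the sum of the $F_n(x)$ by $O(N\psi(N)\log N+N^{-3/10})$. Otherwise $N<q^{2-\eta}$, so
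\[
F_n(x)\le\sqrt{\psi(n)}/q\le N^{-1/2-1/(2-\eta)}.
\]
Hence $\fS(x)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
We first find $c_k>0$ and $x_k\in\Q$ such that, for almost every $x$,
\begin{equation}\label{cauchy}
x\in E\iff\sum_k\frac{c_k}{|x-x_k|}=\infty.
\end{equation}
For $i\in\N$, let $V_i$ be a non-empty finite union of bounded open intervals with $|(V_i\triangle E)\cap[-i,i]|\le2^{-i}$. For $h$ the reciprocal of a large integer, put
\[
P_i(x)=\frac h{\log(1/h)}\sum_{y\in h\Z\cap V_i}\frac1{|x-y|}.
\]
As $h\to0$, we have $\liminf P_i\ge2$ on $V_i$, and $P_i\to0$ off $\overline{V_i}$. We may therefore choose $h$ so that, on $[-i,i]$ and outside a set of measure $2^{-i}$, we have $P_i\ge1$ on $V_i$ and $P_i\le2^{-i}$ off $V_i$. By Borel--Cantelli, the series $\sum_iP_i$ satisfies \eqref{cauchy}.

Next, choose positive rationals $\kappa_k$ recursively, each sufficiently small in terms of $k$, $c_k$, $x_k$ and the earlier choices. Put
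\[
\xi_1=(1,0),\qquad\xi_{k+1}=\xi_k+\kappa_k(1,-x_k),\qquad(a,b)=\lim_k\xi_k,
\]
so that $a>1$. Write $\xi_k=(r_k/q_k,s_k/q_k)$ with $(q_k,r_k,s_k)$ primitive. This triple satisfies
\[
\eps\le2q_k\kappa_k(1+|x_k|),\qquad\lam(x)=q_k\kappa_k(x-x_k)+O\bigl(q_k\kappa_k^2(1+|x|)\bigr).
\]
Let $N_0=0$ and $N_k=\lfloor\kappa_k^{-3/4}\rfloor$. Define the non-increasing function
\[
\psi(n)=\psi_k:=\frac{c_kq_k\kappa_k}{\log(1/\kappa_k)}\qquad(N_{k-1}<n\le N_k).
\]
Put $n_k=\max\{N_{k-1},q_k^2,32\}$. Every $n\in(n_k,N_k]$ is resonant with triple $(q_k,r_k,s_k)$. As $\kappa_k$ is small, the terms with $N_{k-1}<n\le n_k$ contribute $O(2^{-k})$ to $\fS(x)$, and so do the logarithmic parts of the terms with $n_k<n\le N_k$.

For almost every $x$ and all large $k$, we have $|x-x_k|\ge\kappa_k^{1/8}$. It follows that
\[
|\lam(x)|\asymp q_k\kappa_k|x-x_k|,\qquad N_k|\lam(x)|<1/2,\qquad n_k|\lam(x)|\le q_k\sqrt{\psi_k},
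\]
and that $N_k|\lam(x)|/(q_k\sqrt{\psi_k})$ lies between $\kappa_k^{-1/9}$ and $\kappa_k^{-1/3}$. Therefore
\[
\sum_{n_k<n\le N_k}F_n(x)=\sum_{n_k<n\le N_k}\frac{\psi_k}{n|\lam(x)|+q_k\sqrt{\psi_k}}\asymp\frac{\psi_k\log(1/\kappa_k)}{|\lam(x)|}\asymp\frac{c_k}{|x-x_k|}.
\]
The result now follows from \eqref{cauchy} and Theorem \ref{exact}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BL} D. Badziahin and J. Levesley, \emph{A note on simultaneous and multiplicative Diophantine approximation on planar curves}, Glasg. Math. J. 49 (2007).
\bibitem{BDV} V. Beresnevich, D. Dickinson and S. Velani, \emph{Measure theoretic laws for lim sup sets}, Mem. Amer. Math. Soc. 179 (2006).
\bibitem{BHV} V. Beresnevich, A. Haynes and S. Velani, \emph{Sums of reciprocals of fractional parts and multiplicative Diophantine approximation}, Mem. Amer. Math. Soc. 263 (2020).
\bibitem{Cas} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.
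\bibitem{Chow} S. Chow, \emph{Bohr sets and multiplicative Diophantine approximation}, Duke Math. J. 167 (2018).
\bibitem{CSTY} S. Chow, R. Srivastava, N. Technau and H. Yu, \emph{Rational points in hyperbolic regions and multiplicative Diophantine approximation on manifolds}, arXiv:2602.11012.
\bibitem{CT} S. Chow and N. Technau, \emph{Littlewood and Duffin--Schaeffer-type problems in Diophantine approximation}, Mem. Amer. Math. Soc. 296 (2024).
\bibitem{CY} S. Chow and L. Yang, \emph{Effective equidistribution for multiplicative Diophantine approximation on lines}, Invent. Math. 235 (2024).
\bibitem{CYu} S. Chow and H. Yu, \emph{Moment transference principles and multiplicative Diophantine approximation on hypersurfaces}, arXiv:2408.10911.
\bibitem{DJ} S. Datta and S. Jana, \emph{Multiplicative Diophantine approximation on nondegenerate planar curves}, arXiv:2612.20652.
\bibitem{DS} R. J. Duffin and A. C. Schaeffer, \emph{Khintchine's problem in metric Diophantine approximation}, Duke Math. J. 8 (1941).
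\bibitem{Gal} P. Gallagher, \emph{Metric simultaneous Diophantine approximation}, J. London Math. Soc. 37 (1962).
\bibitem{Hua} J.-J. Huang, \emph{Extremal affine subspaces and Khintchine--Jarn\'ik type theorems}, Geom. Funct. Anal. 34 (2024).
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{Kle} D. Kleinbock, \emph{Extremal subspaces and their submanifolds}, Geom. Funct. Anal. 13 (2003).
\bibitem{Sch} W. M. Schmidt, \emph{Metrical theorems on fractional parts of sequences}, Trans. Amer. Math. Soc. 110 (1964).
\bibitem{Str} A. Str\"ombergsson, \emph{An effective Ratner equidistribution result for $\SL(2,\R)\ltimes\R^2$}, Duke Math. J. 164 (2015).
\bibitem{SSV} A. Str\"ombergsson, A. S\"odergren and P. Vishe, \emph{Effective equidistribution of unipotent orbits in homogeneous spaces of $\mathrm{ASL}(2,\R)\ltimes\R^k$}, preprint.
\bibitem{Szu} P. Sz\"usz, \emph{\"Uber die metrische Theorie der Diophantischen Approximation}, Acta Math. Acad. Sci. Hungar. 9 (1958).
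\end{thebibliography}

\end{document}
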